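\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathrm H}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Submanifolds with ample normal bundle]{Fundamental groups of submanifolds with ample normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a submanifold of a complex projective manifold $X$, with ample normal bundle and with dimension greater than its codimension. We prove that the topological fundamental group of $Z$ is that of the complement in $X$ of the divisors missing $Z$. In particular, the Lefschetz theorem for homotopy groups holds for transverse sections of every ample vector bundle of rank less than $\frac12\dim X$.
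\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
By the Lefschetz theorem, a smooth ample divisor in a projective manifold of dimension at least three has the same fundamental group as the ambient manifold. In higher codimension, the model statement is due to Barth and Larsen \cite{BL}: a submanifold $Z$ of $\PP^n$ is simply connected as soon as $2\dim Z>n$. This theorem has been extended to higher homotopy groups \cite{Lar} and to other homogeneous spaces \cite{So82}, and it is a consequence of the connectedness theorem \cite{FH, FL}. All these results rely on the homogeneity of the ambient space.
\par\medskip
In an arbitrary projective manifold $X$, a submanifold need not move. The natural substitute, studied systematically since Hartshorne's book \cite{Ha}, is the ampleness of the normal bundle, which is automatic in $\PP^n$. The problem is then to decide whether the Barth--Larsen theorem survives under this hypothesis alone. Following work of Nori \cite{No}, the image of the fundamental group was controlled by Napier and Ramachandran.
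\begin{Theorem}[\cite{NR}]
Let $Z$ be a connected submanifold of positive dimension with ample normal bundle in a projective manifold $X$. Then the image of $\pi_1(Z)$ has finite index in $\pi_1(X)$.
\end{Theorem}
The kernel is harder to reach, because coverings of $Z$ must now be extended to $X$. In the cases where formal vector bundles along $Z$ can be algebraized, as in the work of Grothendieck \cite{SGA} and Faltings \cite{Fa}, one can extend finite coverings and local systems of finite rank. But these do not determine the topological fundamental group.
\par\medskip
We solve the problem in the full range of the Barth--Larsen theorem. By a theorem of Ottem \cite{Ot16}, a submanifold of positive dimension with ample normal bundle meets all but finitely many prime divisors. These divisors turn out to be the only obstruction.
\begin{theorem}\label{main}
Let $X$ be a complex projective manifold, and let $Z$ be a connected submanifold with ample normal bundle such that $2\dim Z>\dim X$. Let $\Delta$ be the union of the prime divisors of $X$ that are disjoint from $Z$. Then the morphism
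\[
\pi_1(Z)\longrightarrow\pi_1(X\setminus\Delta)
\]
of topological fundamental groups is an isomorphism.
\end{theorem}
Thus $\pi_1(Z)\simeq\pi_1(X)$ whenever $Z$ meets every divisor, for instance if $X$ has Picard number one, or if $Z$ is ample in the sense of \cite{Ot12}. For $X=\PP^n$ we recover the theorem of Barth and Larsen, and for ample divisors that of Lefschetz. The inequality cannot be relaxed, since $\PP^4$ contains abelian surfaces. Nor can $\Delta$ be omitted. Let a cyclic group $G$ of prime order act on $\PP^n$, $n\geq3$, with isolated fixed points, and let $Z$ be the quotient of a smooth invariant hypersurface avoiding these points. Then $\pi_1(Z)=G$, whereas a resolution of $\PP^n/G$ is simply connected.
\par\medskip
Our main application concerns the zero locus $Z$ of a section of an ample vector bundle $E$ of rank $e$ on a projective manifold $X$ of dimension $n$. Sommese \cite{So78} proved that $\HH_i(X,Z;\Z)=0$ for $i\leq n-e$. The same vanishing for homotopy groups is known if $E$ is globally generated \cite{La84, Ok}, and follows from Morse theory if $E$ is Griffiths positive \cite{Gr}; see \cite[\S7.1]{PAG}. Ample bundles are now known not to be Griffiths positive in general \cite{DX, OAI}. Moreover, the complement of a submanifold of codimension two with ample normal bundle need not be $2$-convex \cite{LW}, so that the Morse-theoretic proof breaks down already in rank two. We obtain the following result, with no hypothesis on $E$ beyond ampleness.
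\begin{theorem}\label{zero}
Let $E$ be an ample vector bundle of rank $e$ on a projective manifold $X$ of dimension $n>2e$, and let $Z$ be the zero locus of a section of $E$ transverse to the zero section. Then $\pi_i(X,Z)=0$ for all $i\leq n-e$.
\end{theorem}
This does not settle the homotopy version of Sommese's theorem completely: we treat neither the range $e+2\leq n\leq2e$ nor singular zero loci.
\par\medskip
To prove Theorem \ref{main}, we construct formal $L^2$ sections of an ample line bundle along the universal covering of $Z$, we show that they converge, and we continue them analytically along all paths of $X\setminus\Delta$. The first step is the main one. It consists in truncating the cohomology of the infinitesimal neighbourhoods of $Z$ inside Beilinson's resolution \cite{Bei}, and measuring the error by a von Neumann dimension. The use of $L^2$ sections on coverings for Lefschetz theorems is taken from \cite{NR}, and the relevant cohomology theory from \cite{At, CD, Ey}.

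\section{Notations and conventions}
Manifolds are connected and submanifolds are closed. We fix a projective manifold $X$ of dimension $n$ and a submanifold $Z$ of dimension $d$ and codimension $e\geq1$, with ideal sheaf $I$ and ample normal bundle $N$. We assume that $d>e$; in particular $d\geq2$. The divisor $\Delta$ is as in Theorem \ref{main}.
\par\medskip
We fix a point $z$ of $Z$, a very ample line bundle $L$ on $X$, and a finite morphism $p\colon X\to\PP^n$, \'etale at $z$, with $p^*\oo(1)=L$. We put $T_r=\oo_X/\mathfrak m_z^r$. This sheaf has length $\binom{r+n-1}{n}$. We write $F(k)$ for $F\otimes L^k$, and we identify $T_r(k)$ with $T_r$ by trivializing $L$ near $z$.
\par\medskip
Objects of the bounded coherent derived category $\Db(X)$ are represented by bounded complexes of vector bundles, and tensor products in $\Db(X)$ are derived. For $q\geq1$, we put $G_q=\mathcal Ext^e(\oo_X/I^q,\oo_X)$. Since $I^j/I^{j+1}=S^jN^*$, the derived dual of $\oo_X/I^q$ is $G_q[-e]$, and there are exact sequences
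\begin{equation}\label{Gq}
0\longrightarrow G_q\longrightarrow G_{q+1}\longrightarrow S^qN\otimes\det N\longrightarrow0,
\end{equation}
with $G_1=\det N$. Let $\kappa_q\colon G_q[-e]\to\oo_X$ be the dual of the projection $\oo_X\to\oo_X/I^q$. In degree zero, $\kappa_q\otimes T_r$ induces the inclusion
\begin{equation}\label{local}
\mathcal H^0\bigl(G_q[-e]\otimes T_r\bigr)=\mathcal Hom(\oo_X/I^q,T_r)=\mathfrak m_z^{\,r-q}/\mathfrak m_z^{\,r}\subset T_r ,
\end{equation}
where $\mathfrak m_z^{\,j}=\oo_X$ for $j\leq0$. This inclusion is an equality if $q\geq r$. If $q$ is fixed, its source has length $O(r^{n-1})$.

\section{\texorpdfstring{$L^2$}{L2} cohomology along a submanifold}\label{L2}
Put $\Gamma=\pi_1(Z,z)$ and $\ell=\ell^2(\Gamma)$. Let $\NN$ be the von Neumann algebra of bounded operators on $\ell$ commuting with left translations. We use L\"uck's dimension \cite[Chapter 6]{Lu}. It is defined for \emph{all} $\NN$-modules in the algebraic sense, takes values in $[0,\infty]$, and is additive in short exact sequences. On Hilbert modules it is the usual von Neumann dimension (see also \cite[Appendix A]{KPV}). In particular $\dim\ell=1$. If $\gamma\neq1$, the subspace $\ell^\gamma$ fixed by $\gamma$ has dimension at most $\frac12$, namely the inverse of the order of $\gamma$.
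\par\medskip
The left regular representation defines a flat Hilbert bundle $\mathcal L$ on a tubular neighbourhood of $Z$. Let $\mathcal A$ be the sheaf on $Z$ of germs, in the variables of $X$, of holomorphic sections of $\mathcal L$. Its stalks are spaces of convergent power series in $n$ variables with coefficients in $\ell$. For a bounded complex $P$ of vector bundles on $X$, we define the $\NN$-modules
\[
\HH^i_{(2)}(P)=\mathbb H^i\bigl(Z,\mathcal A\otimes_{\oo_X}P\bigr).
\]
An acyclic bounded complex of vector bundles is locally split, so we obtain a cohomological functor on $\Db(X)$.
\par\medskip
Local coordinates form a regular sequence on the stalks of $\mathcal A$. Using Koszul resolutions, we see that if $V$ is a vector bundle on $Z$, then $\HH^i_{(2)}(V)$ is the cohomology of the sheaf of holomorphic sections of $\mathcal L\otimes V$ on $Z$. By d\'evissage, the derived tensor product of $\mathcal A$ with $\oo_X/I^q$ is the sheaf $\mathcal A/I^q\mathcal A$. For the same reason, if $P$ is supported at $z$, then
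\begin{equation}\label{point}
\HH^i_{(2)}(P)=\ell\otimes_\C\mathcal H^i(P)_z .
\end{equation}
The following facts belong to the theory of \cite{At, CD, Ey}. We recall the proof in the form we need.
\begin{proposition}\label{vanishing}
Let $V$ be a vector bundle on $Z$.
\begin{enumerate}
\item[(i)] The modules $\HH^i_{(2)}(V)$ have finite dimension and vanish unless $0\leq i\leq d$. Besides, $\dim\HH^0_{(2)}(V(k))=O(k^d)$ as $k\to\infty$.
\item[(ii)] If $j$ is large enough, then $\HH^i_{(2)}(S^jN\otimes V)=0$ for $i>0$, and $\HH^i_{(2)}(S^jN^*\otimes V)=0$ for $i<d$.
\end{enumerate}
\end{proposition}
\begin{proof}
The Dolbeault lemma holds with values in a Hilbert space, so $\HH^i_{(2)}(V)$ is computed by smooth $(0,*)$-forms with values in $\mathcal L\otimes V$. These are the $V$-valued forms on the universal covering of $Z$ all of whose derivatives are square integrable. Fix a K\"ahler metric on $Z$ and a metric on $V$. Let $\square$ be the $\dbar$-Laplacian on the covering, and $\Pi$ its spectral projector for $[0,1]$. The operator $\dbar^*\square^{-1}(1-\Pi)$ is a homotopy between the identity and $\Pi$. The image of $\Pi$ has finite dimension because $\Pi$ has a smooth $\Gamma$-invariant kernel \cite{At}. This gives the first assertion.

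In the same way, the cohomology vanishes in every degree where $\square$ is bounded below by a positive constant. If $W$ is Nakano positive, the Bochner--Kodaira--Nakano inequality gives such a bound on $W$-valued $(d,i)$-forms for $i>0$. The Hodge star operator transfers it to $W^*$-valued $(0,d-i)$-forms. Hence
\[
\HH^i_{(2)}(K_Z\otimes W)=0\ \text{ for } i>0,\qquad \HH^i_{(2)}(W^*)=0\ \text{ for } i<d.
\]
In particular, Atiyah's index theorem gives $\dim\HH^0_{(2)}(V(k))=\chi(Z,V(k))$ for large $k$.

For (ii), it remains to see that for every bundle $V'$, the bundle $S^jN\otimes V'$ is Nakano positive for large $j$. Choose $b$ such that $V'(b)$ is Nakano positive. Let $\PP(N)\to Z$ be the bundle of one-dimensional quotients. For large $j$, the line bundle $\oo(j+e)\otimes(\det N\otimes L^b)^{-1}$ is ample on $\PP(N)$. By Berndtsson's theorem \cite{Ber}, the direct image of its product with $K_{\PP(N)/Z}$ is Nakano positive. This direct image is $S^jN\otimes L^{-b}$, and a tensor product of Nakano positive bundles is Nakano positive.
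\end{proof}

\section{Truncation of Beilinson's resolution}\label{trunc}
In this section, $\HH^i(P)$ stands either for $\HH^i_{(2)}(P)$ or for the ordinary hypercohomology $\mathbb H^i(X,P)$. In the second case we put $\NN=\ell=\C$ and $\mathcal A=\oo_X$; formula (\ref{point}) and Proposition \ref{vanishing} then hold by Serre's vanishing and duality theorems.
\par\medskip
Let $\mathcal B$ be the category of finite direct sums of the line bundles $\oo,\oo(1),\dots,\oo(n)$ on $\PP^n$. Let $\mathcal C$ be the abelian category of $\C$-linear functors from $\mathcal B$ to $\NN$-modules. If $M$ is a complex in $\mathcal C$ and $B$ is a bounded complex in $\mathcal B$, we write $M(B)$ for the associated total complex. By Beilinson's theorem \cite{Bei}, the bounded homotopy category of $\mathcal B$ is equivalent to $\Db(\PP^n)$. We thus get a bifunctor
\[
\mathrm D(\mathcal C)\times\Db(\PP^n)\longrightarrow\mathrm D(\NN),\qquad (M,Q)\longmapsto M(Q),
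\]
exact in each variable. We measure the size of $M$ by
\[
|M|=\sum_{a=0}^n\sum_{i}\dim\HH^i\bigl(M(\oo(a))\bigr).
\]
Let $J$ be the ideal sheaf of the point $p(z)$ in $\PP^n$.
\begin{lemma}\label{jets}
There is a constant $c_0$, depending only on $n$, with the following property. For all $M$ in $\mathrm D(\mathcal C)$ and $r\geq1$, if $k=r+n$ and $Q_r=\oo(k)/J^r\oo(k)$, then
\[
\dim\coker\Bigl(\HH^0\bigl(M(\oo(k))\bigr)\longrightarrow\HH^0\bigl(M(Q_r)\bigr)\Bigr)\leq c_0\,|M|\,r^{n-1}.
\]
\end{lemma}
\begin{proof}
The ideal $(x_1,\dots,x_n)^r$ has a linear resolution of length $n-1$. Computing Tor with the Koszul complex, we see that its $i$-th Betti number is at most $\binom ni\binom{r+n-1}{n-1}$. Therefore $J^r\oo(k)$ has a resolution whose terms are sums of $\oo(n),\dots,\oo(1)$, of total rank at most $c_0r^{n-1}$. It follows that $\HH^1\bigl(M(J^r\oo(k))\bigr)$, which contains our cokernel, has dimension at most $c_0|M|r^{n-1}$.
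\end{proof}
If $P$ is a bounded complex of vector bundles on $X$ and $B$ is in $\mathcal B$, let $M_P(B)$ be the complex of global sections of the Godement resolution of $\mathcal A\otimes P\otimes p^*B$. This defines an exact functor $P\mapsto M_P$ from $\Db(X)$ to $\mathrm D(\mathcal C)$, and
\begin{equation}\label{eval}
\HH^i\bigl(M_P(Q)\bigr)=\HH^i(P\otimes p^*Q)
\end{equation}
functorially in $P$ and in $Q\in\Db(\PP^n)$. We will apply Lemma \ref{jets} to a \emph{truncation} of $M_P$, which need not come from an object of $\Db(X)$.
\begin{proposition}\label{key}
Let $(F_q)_{q\geq1}$ be coherent sheaves on $X$, and let $u_q\colon G_q[-e]\to F_q$ be morphisms in $\Db(X)$. Assume that the numbers
\[
\dim\HH^i\bigl(F_q(a)\bigr),\qquad 0\leq i\leq e,\quad 0\leq a\leq n,
\]
are bounded independently of $q$, and that $\HH^i(F_q(a))=0$ for $i<0$. Then there are constants $c$ and $q_0$ such that, for all $q\geq q_0$ and $r\geq1$, the image of $\HH^0(u_q\otimes T_r)$ in
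\[
R=\coker\Bigl(\HH^0\bigl(F_q(r+n)\bigr)\longrightarrow\HH^0(F_q\otimes T_r)\Bigr)
\]
has dimension at most $c\,r^{n-1}$.
\end{proposition}
\begin{proof}
By Proposition \ref{vanishing}, we can choose $q_0$ such that $\HH^i(S^jN\otimes\det N\otimes L^a)=0$ for $i>0$, $j\geq q_0$ and $0\leq a\leq n$. Let $q\geq q_0$, and put
\[
k=r+n,\qquad G=G_{q_0}[-e],\qquad G'=(G_q/G_{q_0})[-e].
\]
Let $F'$ be a cone of the composite $G\to G_q[-e]\to F_q$. We have a morphism of distinguished triangles
\[
\begin{array}{ccccccc}
G&\longrightarrow&G_q[-e]&\longrightarrow&G'&\longrightarrow&G[1]\\[2pt]
\big\Vert&&\big\downarrow{\scriptstyle u_q}&&\big\downarrow{\scriptstyle u'}&&\big\Vert\\[2pt]
G&\longrightarrow&F_q&\longrightarrow&F'&\longrightarrow&G[1].
\end{array}
\]
By (\ref{Gq}) and the choice of $q_0$, the complex $M_{G'}$ has cohomology only in degree $e$. Hence the morphism induced by $u'$ factors as
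\begin{equation}\label{factor}
M_{G'}\longrightarrow M\longrightarrow M_{F'},\qquad\text{where } M=\tau^{\leq e}M_{F'}.
\end{equation}
Since $\dim\HH^i(F'(a))\leq\dim\HH^i(F_q(a))+\dim\HH^{i+1}(G(a))$, we have $|M|\leq\beta$ for a constant $\beta$ independent of $q$.

Let $R'$ be the cokernel of $\HH^0(F'(k))\to\HH^0(F'\otimes T_r)$. As $p$ is flat and is \'etale at $z$, the sheaf $T_r$ is a direct summand of $p^*Q_r$. By (\ref{eval}) and (\ref{factor}), the map $\HH^0(G'\otimes T_r)\to R'$ factors through the composite
\[
\HH^0\bigl(M(Q_r)\bigr)\longrightarrow\HH^0(F'\otimes p^*Q_r)\longrightarrow\HH^0(F'\otimes T_r)\longrightarrow R'.
\]
By functoriality, this composite vanishes on the image of $\HH^0(M(\oo(k)))$. Lemma \ref{jets} now shows that the image of $\HH^0(G'\otimes T_r)$ in $R'$ has dimension at most $c_0\beta r^{n-1}$. The same bound follows for the image of $\HH^0(G_q[-e]\otimes T_r)$ in $R'$.

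It remains to bound the kernel of $R\to R'$. By the lower triangle, the kernel of $\HH^0(F_q\otimes T_r)\to\HH^0(F'\otimes T_r)$ is a quotient of $\HH^0(G\otimes T_r)$, and the cokernel of $\HH^0(F_q(k))\to\HH^0(F'(k))$ embeds in $\HH^1(G(k))$. Therefore
\[
\dim\ker(R\to R')\leq\dim\HH^0(G\otimes T_r)+\dim\HH^{1-e}\bigl(G_{q_0}(k)\bigr).
\]
The right-hand side does not depend on $q$. Its first term is $O(r^{n-1})$ by (\ref{local}) and (\ref{point}). By Proposition \ref{vanishing}, its second term vanishes if $e\geq2$, and is $O(k^{n-1})$ if $e=1$.
\end{proof}

\section{Formal sections}
We apply Proposition \ref{key} once in each cohomology theory. A \emph{formal $L^2$ section} of $L^k$ is an element of $\varprojlim_q\HH^0_{(2)}(L^k/I^qL^k)$. Such a section has a jet at $z$ in $\ell\otimes T_r$.
\begin{proposition}\label{existence}
There is a constant $c$ such that, for every $r\geq1$, the quotient of $\ell\otimes T_r$ by the jets of formal $L^2$ sections of $L^{r+n}$ has dimension at most $c\,r^{n-1}$.
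\end{proposition}
\begin{proof}
Take $F_q=\oo_X/I^q$, and let $u_q$ be the composite of $\kappa_q$ with the projection $\oo_X\to F_q$. For $i\leq e$, we have
\[
\dim\HH^i_{(2)}\bigl(F_q(a)\bigr)\leq\sum_{j\geq0}\dim\HH^i_{(2)}(S^jN^*\otimes L^a).
\]
\emph{Since $e<d$}, this sum is finite by Proposition \ref{vanishing}. Hence Proposition \ref{key} applies. If $q\geq r$, then $\HH^0_{(2)}(u_q\otimes T_r)$ is the identity of $\ell\otimes T_r$, by (\ref{local}) and (\ref{point}). Thus, for $k=r+n$ and $q\geq\max(q_0,r)$, the cokernel of
\[
\HH^0_{(2)}\bigl(F_q(k)\bigr)\longrightarrow\ell\otimes T_r
\]
has dimension at most $c\,r^{n-1}$. Now fix $r$. As $d\geq2$, the modules $\HH^0_{(2)}$ and $\HH^1_{(2)}$ of $S^qN^*\otimes L^k$ vanish for all large $q$. For such $q$, the module $\HH^0_{(2)}(F_q(k))$ is the module of all formal $L^2$ sections of $L^k$.
\end{proof}
\begin{proposition}\label{rational}
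Let $A$ be a line bundle on $X$. The space $\varprojlim_q\HH^0(X,A/I^qA)$ of formal sections of $A$ along $Z$ has finite dimension, and each of its elements is a rational section of $A$ that is regular on $X\setminus\Delta$.
\end{proposition}
\begin{proof}
The first assertion holds because $S^jN^*\otimes A$ has no nonzero section for large $j$. Let $\sigma$ be a formal section, put $V=A\oplus\oo_X$, and define $F_q$ by the exact sequence
\[
0\longrightarrow F_q\longrightarrow V\xrightarrow{\ (f,g)\,\mapsto\, f-g\sigma\ }A/I^qA\longrightarrow0.
\]
As in the previous proof, $\dim\HH^{i-1}(X,(A/I^qA)(a))$ is bounded for $i\leq e$ and $0\leq a\leq n$. So the sheaves $F_q$ satisfy the hypothesis of Proposition \ref{key} for ordinary cohomology.

The sheaf $G_q$ is killed by $I^q$, so we can form the composite
\[
v_q\colon\ G_q[-e]\xrightarrow{\ (\sigma,1)\ }G_q[-e]\otimes V\xrightarrow{\ \kappa_q\otimes V\ }V.
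\]
After formal completion along $Z$, the morphism $v_q$ becomes $(\sigma,1)\circ\kappa_q$, and its composite with $V\to A/I^qA$ becomes zero. Completion does not change morphisms from a perfect complex to $A/I^qA$. Hence this composite is zero in $\Db(X)$, and $v_q$ lifts to a morphism $u_q\colon G_q[-e]\to F_q$.

The second component of $v_q$ is $\kappa_q$. By (\ref{local}), the image of $\HH^0(u_q\otimes T_r)$ has dimension at least $\binom{r+n-1}n$ if $q\geq r$. Fix $r$ such that this number exceeds $c\,r^{n-1}$, and put $k=r+n$. Proposition \ref{key} gives $\HH^0(X,F_q(k))\neq0$ for all large $q$. These spaces form a decreasing sequence in the finite-dimensional space $\HH^0(X,V(k))$, so they contain a common nonzero element $(f,g)$. Then $f=g\sigma$, which forces $g\neq0$, and $\sigma=f/g$ is rational. By faithful flatness of completion, $f/g$ is regular at every point of $Z$. Its polar divisor is therefore contained in $\Delta$.
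\end{proof}

\section{Convergence}
Positivity of the normal bundle is known to force the convergence of formal objects \cite{CG, Hi}. We need this with coefficients in a Hilbert bundle, and we give a direct proof.
\begin{proposition}\label{convergence}
Every formal $L^2$ section $f$ of $L^k$ is the expansion of a holomorphic section of $\mathcal L\otimes L^k$ on a neighbourhood of $Z$.
\end{proposition}
\begin{proof}
It suffices to show that the Taylor series of $f$ converges at every point $x$ of $Z$. Indeed, the coefficients of $f$ in the normal variables are holomorphic on $Z$. The sum of the series at $x$ thus has expansion $f$ at all nearby points of $Z$, and these sums glue.

By Bertini's theorem, there is a smooth curve $C$ through $x$ cut out on $Z$ by $d-1$ sections of $L$. Its normal bundle $N_{C/X}$ is an extension of ample bundles, so it is ample. On a curve, an ample bundle carries a Griffiths positive metric \cite{Um, CF}. We fix such a metric on $N_{C/X}$, and we regard $f$ as a formal section along $C$.

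Near a given point of $C$, choose coordinates $(t,w)\in\C\times\C^{n-1}$ centred at this point, such that $C=\{w=0\}$ and the frame $(\partial/\partial w_j)$ of $N_{C/X}$ is normal at $t=0$. If $|w|_t$ is the norm of $w$ in the fibre over $t$, then
\[
|w|_t^2=|w|^2-|t|^2\langle\Theta w,w\rangle+O(|t|^3|w|^2)
\]
with $\Theta$ positive definite. Taking first $\rho$ small and then $\eta$ much smaller, we find $\theta<1$ such that
\begin{equation}\label{gain}
|w|_{t'}\leq\theta\,|w|_t\qquad\text{for } |t|\leq\eta \text{ and } |t'|=\rho.
\end{equation}
We can assume that the chart and a trivialization of $\mathcal L\otimes L^k$ are defined near the closed disc $\{|t|\leq\rho,\ w=0\}$. Choose finitely many such charts, indexed by $i$, such that the open discs $\{|t|<\eta_i\}$ cover $C$. We take the same $\theta$ for all charts, and fix $\theta'$ with $\theta<\theta'<1$. In the $i$-th chart, put
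\[
K_i=\{\,|t|\leq\eta_i,\ |w|_t\leq\varepsilon\,\}.
\]
A change of chart multiplies $|w|_t$ by $1+O(|w|)$ and moves the base point by $O(|w|)$. By compactness, the following therefore holds if $\varepsilon$ is small enough:
\begin{itemize}
\item[$(*)$] if $|t|=\rho_i$ and $|w|_t\leq\theta'\varepsilon$ in the $i$-th chart, then the disc $\{(t,\lambda w):|\lambda|\leq1\}$ is contained in one of the sets $K_j$.
\end{itemize}

In the $i$-th chart, write $f=\sum_mf_{i,m}(t,w)$, where $f_{i,m}$ is homogeneous of degree $m$ in $w$. Put
\[
P_{i,m}=\sum_{l\leq m}f_{i,l},\qquad a_m=\max_i\,\sup_{K_i}\|P_{i,m}\|.
\]
The local sections $P_{i,m}$ and $P_{j,m}$ agree to order $m$ along $C$. Restrict $P_{j,m}$ to a disc as in $(*)$, and read it in the $i$-th trivialization. We get a holomorphic function of $\lambda$ whose coefficient of $\lambda^m$ is $f_{i,m}(t,w)$. It is bounded by $Ba_m$, where $B$ depends only on the transition functions. Cauchy's inequality gives
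\[
\|f_{i,m}(t,w)\|\leq Ba_m\qquad\text{for } |t|=\rho_i \text{ and } |w|_t\leq\theta'\varepsilon.
\]
Now let $(t,w)$ be in $K_i$. By (\ref{gain}), this bound applies to $(t',(\theta'/\theta)w)$ whenever $|t'|=\rho_i$. The maximum principle in the first variable yields
\begin{equation}\label{geom}
\sup_{K_i}\|f_{i,m}\|\leq B(\theta/\theta')^m a_m.
\end{equation}
Hence $a_m\leq a_{m-1}+B(\theta/\theta')^ma_m$. As $\sum(\theta/\theta')^m$ converges, the sequence $(a_m)$ is bounded. By (\ref{geom}) again, the series converges normally on each $K_i$.
\end{proof}

\section{Locally Stein domains}
A \emph{domain over $X$} is a connected Hausdorff complex manifold $Y$ with a local biholomorphism $\pi\colon Y\to X$. It is \emph{locally Stein} if every point of $X$ has a neighbourhood whose preimage has Stein components. We refer to \cite{JP} for the classical theory. The next statement is proved by the $L^2$ method, along the lines of \cite{NR}; see \cite{Di} for closely related extension theorems.
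\begin{proposition}\label{domain}
Let $\pi\colon Y\to X$ be a locally Stein domain admitting a section over a neighbourhood of $Z$. Then $\pi$ is injective, and its image contains $X\setminus\Delta$.
\end{proposition}
\begin{proof}
Put $A_m=K_X\otimes L^m$. By Proposition \ref{rational} and the identity theorem, $\HH^0(Y,\pi^*A_m)$ has finite dimension and consists of pullbacks of rational sections that are regular on $X\setminus\Delta$.

Give $L$ the Fubini--Study metric, and denote by $\omega$ both its curvature form and the pullback of this form to $Y$. We use the following form of H\"ormander's estimate. Let $\varphi$ be a quasi-plurisubharmonic function on $Y$ with $i\partial\dbar\varphi\geq-(m-1)\omega$. Let $v$ be a smooth $\dbar$-closed $(n,1)$-form with values in $\pi^*L^m$ such that $|v|^2e^{-\varphi}$ is integrable. Then there is $u$ with
\begin{equation}\label{hormander}
\dbar u=v,\qquad\int_Y|u|^2e^{-\varphi}\leq\int_Y|v|^2e^{-\varphi}.
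\end{equation}
Indeed, the preimage of the complement of a hyperplane section is locally Stein over a Stein manifold, hence is Stein \cite{DG}. The estimate holds there, and the equation extends across the hypersurface because $u$ is locally square integrable \cite{De}.

For $x$ in $X$, let $\psi_x\leq0$ be the logarithm of the squared chordal distance to $x$ in the projective embedding. Then $i\partial\dbar\psi_x\geq-\omega$, and $e^{-n\psi_x}$ is not integrable at $x$.

\smallskip
\emph{Injectivity.} Let $y\neq y'$ be two points over $x$. Take a frame $s$ of $\pi^*A_{n+1}$ near $y$, and a cut-off function $\chi$ equal to $1$ near $y$ whose support contains no other point of $\pi^{-1}(x)$. Apply (\ref{hormander}) to $v=\dbar(\chi s)$ and $\varphi=n\,\psi_x\circ\pi$. The solution $u$ vanishes at $y$ and $y'$. So the holomorphic section $\chi s-u$ vanishes at $y'$ but not at $y$, which is impossible for a pullback.

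\smallskip
\emph{The image.} We now view $Y$ as an open subset of $X$. If it does not contain the connected set $X\setminus\Delta$, it has a boundary point $x_0$ outside $\Delta$. Let $\delta$ be the distance to $X\setminus Y$.

There is a continuous function $\varphi_0$ on $Y$ such that $\varphi_0+\log\delta$ is bounded and $i\partial\dbar\varphi_0\geq-b\,\omega$ for some integer $b$. To see this, choose finitely many coordinate balls $B_i''\Subset B_i'\Subset B_i$ such that the $B_i''$ cover $X$ and each $Y\cap B_i$ is pseudoconvex. If $\delta_i$ is the Euclidean distance to the boundary of $Y\cap B_i$, then $-\log\delta_i$ is plurisubharmonic, and $|\log\delta_i-\log\delta|\leq c_1$ on $Y\cap B_i'$ for some $c_1>0$. Let $\chi_i$ be a smooth function with compact support in $B_i'$, equal to $3c_1$ on $B_i''$. Put
\[
\varphi_0(y)=\max\bigl\{-\log\delta_i(y)+\chi_i(y)\ :\ y\in B_i'\bigr\}.
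\]
Near the boundary of $B_i'$, the $i$-th term does not attain the maximum. Thus $\varphi_0$ has the required properties.

Put $m=n+3b+1$, and let $s$ be a frame of $A_m$ near $x_0$. For $y\in Y$ close to $x_0$, choose $\chi$ supported in the ball of centre $y$ and radius $\delta(y)/2$, equal to $1$ on the ball of radius $\delta(y)/4$, with $0\leq\chi\leq1$ and $|d\chi|=O(\delta(y)^{-1})$. Apply (\ref{hormander}) to $v=\dbar(\chi s)$ and $\varphi=n\psi_y+3\varphi_0$. The right-hand side of the estimate is
\[
O\bigl(\delta(y)^{-2}\cdot\delta(y)^{-2n}\cdot\delta(y)^{3}\cdot\delta(y)^{2n}\bigr)=O(\delta(y)).
\]
Hence the holomorphic section $\sigma_y=\chi s-u$ satisfies
\[
\sigma_y(y)=s(y),\qquad\int_Y|\sigma_y|^2e^{-3\varphi_0}=O(\delta(y)).
\]
As $y\to x_0$, the sections $\sigma_y$ therefore tend to zero in a finite-dimensional space of rational sections regular at $x_0$. So they tend to zero uniformly near $x_0$, which contradicts $\sigma_y(y)=s(y)$.
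\end{proof}

\section{The fundamental group}
In this section, we prove Theorem \ref{main}. Let $Y$ be the connected covering of $X\setminus\Delta$ associated with the image of $\pi_1(Z)$. It has a section over a tubular neighbourhood of $Z$. It is locally Stein over $X$, since the complement of a hypersurface in a ball is Stein, and so are its coverings. By Proposition \ref{domain}, this covering has degree one. Hence $\pi_1(Z)\to\pi_1(X\setminus\Delta)$ is surjective.
\par\medskip
Injectivity will follow from the next lemma. The idea of comparing coverings with domains of existence goes back to Kerner \cite{Ke}.
\begin{lemma}\label{monodromy}
Let $f$ be a holomorphic section of $\mathcal L\otimes L^k$ on a tubular neighbourhood $\Omega$ of $Z$. Regard its germ $f_z$ as a germ with values in $\ell\otimes L^k$. If $\gamma\in\Gamma$ has trivial image in $\pi_1(X\setminus\Delta)$, then $\gamma f_z=f_z$.
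\end{lemma}
\begin{proof}
Consider the sheaf on $X$ of holomorphic sections of $\ell\otimes L^k$, where $\ell$ is the trivial Hilbert bundle. Its \'etal\'e space is Hausdorff, and $\Gamma$ acts on it through the values. Let $\mathcal D$ be the connected component of $f_z$. The continuations of $f_z$ along loops in $\Omega$ are its translates under $\Gamma$. Hence $\mathcal D$ is stable under $\Gamma$, and $Y=\mathcal D/\Gamma$ has a section over $\Omega$.

If two sections $g$ and $g'$ are defined on a ball, and a translate of $g$ has the same germ as $g'$ at one point, then this translate equals $g'$ on the whole ball. It follows that $Y$ is Hausdorff, that it is a domain over $X$, and that $\mathcal D\to Y$ is a covering.

We claim that $Y$ is locally Stein. Let $B$ be a coordinate ball of $X$ on which $L$ is trivial. By the Banach--Steinhaus theorem, an $\ell$-valued power series $g$ converges on an open polydisc if and only if $\lambda\circ g$ does for every $\lambda\in\ell^*$. So each component of $\mathcal D|_B$ is the simultaneous domain of existence, over $B$, of a family of scalar germs. By the Cartan--Thullen theorem it is pseudoconvex: $-\log$ of its boundary distance is plurisubharmonic. Balls lift to coverings, so the boundary distances of $\mathcal D|_B$ and $Y|_B$ agree. Thus $Y|_B$ is pseudoconvex, and its components are Stein by Oka's theorem.

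By Proposition \ref{domain}, $Y$ is an open subset of $X$ containing $X\setminus\Delta$. A loop of $Z$ that is null-homotopic in $X\setminus\Delta$ therefore lifts to a loop of $\mathcal D$. This means that $\gamma f_z=f_z$.
\end{proof}
Assume now that $\gamma\neq1$ lies in the kernel of $\pi_1(Z)\to\pi_1(X\setminus\Delta)$. By Proposition \ref{convergence} and Lemma \ref{monodromy}, the jet of every formal $L^2$ section belongs to $\ell^\gamma\otimes T_r$. Since $\dim\ell^\gamma\leq\frac12$, Proposition \ref{existence} gives
\[
\frac12\binom{r+n-1}{n}\leq c\,r^{n-1}
\]
for all $r$. This is false for large $r$, and Theorem \ref{main} is proved.

\section{The homotopy Lefschetz theorem for ample bundles}
We turn to Theorem \ref{zero}. Let $s$ be the given section of $E$, and $Z$ its zero locus. We first repeat Sommese's argument \cite{So78} with local coefficients. On the bundle $\PP(E)$ of one-dimensional quotients, $s$ defines a section of the ample line bundle $\oo(1)$. The complement $U$ of its divisor is a smooth affine variety of dimension $n+e-1$, and $U\to X\setminus Z$ is a locally trivial fibration with fibre $\C^{e-1}$. By \cite{AF}, $X\setminus Z$ has the homotopy type of a CW complex of dimension at most $n+e-1$. For any local system $\mathcal V$ on $X$, Lefschetz duality gives
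\begin{equation}\label{sommese}
\HH_i(X,Z;\mathcal V)\simeq\HH^{2n-i}(X\setminus Z;\mathcal V)=0\qquad\text{for } i\leq n-e.
\end{equation}
As $n-e\geq2$, the locus $Z$ is nonempty and connected, and $\HH^{2n-2}(X\setminus Z;\Q)=0$. The last vanishing implies that $Z$ meets every prime divisor, because $c_1(L)^{n-1}$ has nonzero restriction to such a divisor.
\par\medskip
The normal bundle $E|_Z$ is ample and $\dim Z=n-e>e$. By Theorem \ref{main}, $\pi_1(Z)\simeq\pi_1(X)$. The preimage $\widetilde Z$ of $Z$ in the universal covering $\widetilde X$ of $X$ is thus connected and simply connected. Taking $\mathcal V=\Z[\pi_1(X)]$ in (\ref{sommese}), we get $\HH_i(\widetilde X,\widetilde Z;\Z)=0$ for $i\leq n-e$. The relative Hurewicz theorem completes the proof of Theorem \ref{zero}.

\section{Perspectives}
Following Ottem \cite[\S5]{Ot12}, a submanifold $Z$ of codimension $e$ is \emph{ample} if its normal bundle is ample and $X\setminus Z$ has coherent cohomological dimension $e-1$. Larsen's theorem \cite{Lar} suggests the following extension of Theorem \ref{main}.
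\begin{conjecture}
If $Z$ is an ample submanifold of dimension $d$ and codimension $e$ in a projective manifold $X$, then $\pi_i(X,Z)=0$ for $i\leq d-e+1$.
\end{conjecture}
When $\pi_1(X)$ is finite, our theorem reduces the conjecture to a question of torsion.
\begin{proposition}
Let $Z$ be an ample submanifold of $X$ with $d>e$, and assume that $\pi_1(X)$ is finite. Then $\pi_i(X,Z)$ is a finite abelian group for $2\leq i\leq d$.
\end{proposition}
\begin{proof}
An ample submanifold of positive dimension meets every divisor, and satisfies $\HH_i(X,Z;\Q)=0$ for $i\leq d$ \cite[\S5]{Ot12}. By Theorem \ref{main}, the preimage $\widetilde Z$ of $Z$ in the universal covering $\widetilde X$ is connected and simply connected. It is ample, since $\widetilde X\to X$ is finite and \'etale. The rational Whitehead theorem gives $\pi_i(\widetilde X,\widetilde Z)\otimes\Q=0$ for $2\leq i\leq d$, and these groups are abelian and finitely generated.
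\end{proof}
\begin{remark}
For zero loci with $e+2\leq n\leq2e$, formula (\ref{sommese}) shows only that $\pi_1(Z)\to\pi_1(X)$ is surjective with perfect kernel. We do not know whether this kernel can be nontrivial, even for $n=4$ and $e=2$. Our proof of injectivity uses $E$ only through its restriction to $Z$ and the fact that $Z$ meets every divisor. Abelian surfaces in $\PP^4$ show that these two properties cannot suffice beyond the range $n>2e$.
\end{remark}

\end{document}
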